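# On the Moduli of Principal Bundles over Surfaces with Large Second Chern Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective surface and $G$ an almost simple group. We prove that the moduli stack of slope semistable $G$-bundles on $X$ of a given topological type is irreducible, normal and generically smooth of the expected dimension once the second Chern class is large. This extends the theorems of Donaldson, Gieseker–Li and O'Grady from vector bundles to every almost simple group, and answers a question of Balaji for the moduli of bundles.

**Contents.** 1. Introduction. 2. Controlled sheaves. 3. Special bundles. 4. Degenerations. 5. Existence of degenerations. 6. The Main Results.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface with a very ample divisor $H$, and let $G$ be a connected almost simple group. The topological type of a $G$-bundle $E$ on $X$ is given by $\Delta=c_2(\operatorname{ad}E)$ and a class $\xi\in H^2(X,\pi_1G)$. This paper describes the stack $\mathcal M^\xi_\Delta$ of slope semistable bundles of this type for large $\Delta$, see 6.1.1 and 6.2.1.

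There are two things to prove. The first is that few bundles are obstructed. An obstructed bundle has a nonzero section of $\operatorname{ad}E\otimes K_X$, and following Donaldson we treat nilpotent and non-nilpotent sections separately. A nilpotent section defines a parabolic reduction. We bound the number of moduli of such reductions in 3.1.3, using Lech's inequality at the points where they are undefined. The second is that the unobstructed locus is connected. For this we construct in 4.3.2 a map which adds one instanton to a connected component, and we show that it is eventually surjective and eventually constant.

For vector bundles these results are classical. Donaldson [Don] proved generic smoothness in rank two. Gieseker and Li [GL] and O'Grady [OG] proved generic smoothness and irreducibility in all ranks, and Lieblich [Lie] treated $\mathrm{PGL}_n$. These proofs work with torsion-free sheaves, twisted or not, and their Quot schemes. Outside type $A$, the earlier irreducibility results known to us concern $\mathbb P^2$: framed bundles for all $G$ [BFG], and symplectic bundles (Ottaviani; see [AB], which also discusses the orthogonal case). On an arbitrary surface, moduli spaces were constructed by Gómez and Sols [GS] and by Balaji [Bal], who also proved non-emptiness for large characteristic classes. In [Bal, §7.2] he lists irreducibility, reducedness, generic smoothness and normality as open questions. We prove:

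**Theorem.** *There are constants $\varepsilon>0$ and $\Delta_0$, depending only on $X,H,G$, with the following property. If $\Delta\ge\Delta_0$ and $\mathcal M^\xi_\Delta$ is non-empty, then it is irreducible, normal and a local complete intersection, of dimension*
$$\Delta-\chi(\mathcal O_X)\dim G .$$
*Its general member is stable, and the locus where $H^2(X,\operatorname{ad}E)\neq0$ has codimension at least $\varepsilon\Delta$.*

We do not make the constants explicit, and we make no claim about singularities along the boundary of a compactification.

Several ideas come from earlier work. The induction on $\Delta$ through the boundary is that of Gieseker–Li and O'Grady, and §5 follows O'Grady's plan of restricting to a curve and modifying along it. The grafting of §4 is an algebraic counterpart of Taubes's gluing [Tau]. On curves, the canonical filtration of a nilpotent endomorphism is used to bound numbers of moduli in [BDH] and, for symplectic bundles, in [DR]. The degree estimate in 3.3.2 uses the same filtration.

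Section 2 collects cohomological estimates. Section 3 proves the codimension bound 3.3.2. In Section 4 we determine the component to which a degenerating family belongs, and in Section 5 we show that every component contains such a family. Section 6 assembles the proof.

Characteristic zero is used throughout, notably for the Jacobson–Morozov theorem, generic smoothness of morphisms and complete reducibility.

### Notation

| Symbol | Meaning |
|---|---|
| $\mathfrak g,\ d$ | The Lie algebra of $G$ and its dimension. |
| $\widetilde G,\ e$ | The simply connected cover of $G$, and twice the dual Coxeter number. Thus $e\ge4$. |
| $V$ | The adjoint bundle $\operatorname{ad}E$ of the bundle under discussion. |
| $\mathcal M_\Delta$ | The union of the stacks $\mathcal M_\Delta^\xi$. It is of finite type. |
| $\deg,\ \kappa(F)$ | The degree with respect to $H$, and $-\operatorname{ch}_2(F)$. |
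| $O(1)$ | A quantity bounded in terms of $X,H,G$ and any fixed parameters, independently of $E$ and $\Delta$. |
| $A\lesssim B$ | $A\le cB+c'$ for positive constants $c,c'$ of the same kind. |

Recall that $E$ is semistable if and only if $V$ is slope semistable, and that $V$ is polystable if $E$ is stable [RS]. A $G$-bundle on the complement of a finite set in a smooth surface extends uniquely to the surface. A *rational reduction* is a reduction of structure group over such a complement.

## 2. Controlled sheaves

### 2.1. Cohomological estimates

**Definition 2.1.1.** A torsion-free sheaf attached to a bundle $E\in\mathcal M_\Delta$ is *controlled* if its rank, $\mu_{\max}$ and $\mu_{\min}$ are $O(1)$.

**Lemma 2.1.2.** *Let $F$ and $F'$ be controlled.*

1. *$h^0(F)$ and $h^2(F)$ are $O(1)$.*
2. *The dual of $F$ and its twists by line bundles of degree $O(1)$ are controlled. A subsheaf $F_1\subset F$ of degree $\ge -O(1)$ is controlled, and so is $F/F_1$ if $F_1$ is saturated.*
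3. *$\kappa(F)\ge-O(1)$ and $\kappa(F)\lesssim h^1(F)\lesssim\kappa(F)$.*
4. *If $F,F'$ are locally free, then $F\otimes F'$ is controlled and $\kappa(F\otimes F')\lesssim\kappa(F)+\kappa(F')$.*

*Proof.* Part (2) is immediate. Part (1) is the Le Potier–Simpson bound [HL, 3.3.1] together with Serre duality.

Let $\zeta(F)$ be the component of $c_1(F)$ orthogonal to $H$. By the Hodge index theorem $|\zeta|^2=-\zeta^2$ defines a norm. For a Harder–Narasimhan factor $F_i$ of rank $r_i$, Bogomolov's inequality gives
$$\kappa(F_i)\ge -c_1(F_i)^2/2r_i=|\zeta(F_i)|^2/2r_i-O(1).$$
Hence $\kappa(F)\ge-O(1)$ and $|\zeta(F)|^2\lesssim\kappa(F)$. In particular $|c_1(F)\cdot K_X|\le\kappa(F)+O(1)$. By Riemann–Roch and (1), $h^1(F)=\kappa(F)+\frac12c_1(F)\cdot K_X+O(1)$, which proves (3).

For (4), use the tensor product theorem [HL, 3.1.4], the bound on $|\zeta|$, and the identity $\kappa(F\otimes F')=r'\kappa(F)+r\kappa(F')-c_1(F)c_1(F')$, where $r,r'$ are the ranks. ∎

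Since $c_1(V)=0$, we have $\kappa(V)=\Delta$ and $h^1(V)=\Delta+O(1)$.

### 2.2. Dimensions of loci

For a family of $G$-bundles over a smooth variety $S$, write $T_s\subset H^1(X,V)$ for the image of the Kodaira–Spencer map at $s$.

**Lemma 2.2.1.** *If $S$ dominates an irreducible locally closed substack $\mathcal Z\subset\mathcal M_\Delta$, then $\dim\mathcal Z\le\dim T_s$ for general $s$.*

*Proof.* Give $\mathcal Z$ its reduced structure. At a general point both $\mathcal Z$ and $S\to\mathcal Z$ are smooth, so $\dim\mathcal Z=\dim T_s-\dim\operatorname{Aut}E_s$. ∎

The loci below are defined by the existence of an auxiliary object: a section, a curve of bounded degree, or a saturated subsheaf of bounded degree. For fixed $\Delta$ these objects form bounded families [HL, 1.7.9]. So the loci are constructible, and we may choose $S$ so that the auxiliary object varies in a family over $S$.

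## 3. Special bundles

### 3.1. Parabolic reductions

Fix a Cartan subalgebra and simple roots. Consider the finitely many nonzero elements $h$ of the Cartan subalgebra on which each simple root takes a value in $\{0,1,2\}$. Each gives a grading $\mathfrak g=\bigoplus\mathfrak g_i$ and a parabolic subgroup $P_h$ with Lie algebra $\mathfrak g_{\ge0}$.

A rational reduction of $E$ to $P_h$ defines saturated subsheaves $V_i\subset V$ corresponding to $\mathfrak g_{\ge i}$. They are reflexive, hence locally free. Put $\operatorname{gr}_i=V_i/V_{i+1}$ and $N_i=\operatorname{gr}_i^{\vee\vee}$. The Killing form gives $N_{-i}\cong N_i^\vee$.

**Definition 3.1.1.** Let $b\ge0$. A bundle $E\in\mathcal M_\Delta$ is *$b$-reducible* if it has a rational reduction to some $P_h$ with $\deg V_i\ge-b$ for all $i\ge1$.

Taking $h$ to be a fundamental coweight shows that a bundle which is not $b$-reducible is stable.

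Fix $b$ and such a reduction. Let $\mathscr R\subset V_0$ be the saturated subsheaf corresponding to $\mathbb Ch\oplus\mathfrak g_{\ge1}$. Since $P_h$ fixes $h$ modulo $\mathfrak g_{\ge1}$, the quotient $\mathscr R/V_1$ is an ideal $\mathscr I\subset\mathcal O_X$ of finite colength $l$. By 2.1.2, the sheaves $\mathscr R$, $\mathscr R^\perp$, and $V_i$, $N_i$ for $i\ge1$ are controlled.

**Lemma 3.1.2.** *We have $\Delta\lesssim\kappa(\mathscr R)$.*

*Proof.* We have $\kappa(\mathscr R)=\kappa(V_1)+l$ and
$$\Delta=\sum_i\kappa(N_i)+\sum_i\operatorname{length}(N_i/\operatorname{gr}_i).$$
We bound the first sum in terms of $\kappa(V_1)$ and the second in terms of $l$.

Let $N=\bigoplus_{i\ge1}N_i$. Then $\kappa(N)\le\kappa(V_1)$ and $\kappa(N_{-i})=\kappa(N_i)$. The kernel of the action of $\mathfrak g_0$ on $\mathfrak g_{\ge1}$ is a proper ideal of $\mathfrak g$, so it is zero. Thus $\mathfrak g_0$ is a direct summand of $\operatorname{End}(\mathfrak g_{\ge1})$ as a representation of the Levi quotient, and $N_0$ is a direct summand of $\mathcal End(N)$. By 2.1.2, $\kappa(N_0)\lesssim\kappa(N)$. This deals with the first sum.

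Now work over $A=\mathcal O_{X,x}$. Let $0\ne f\in\mathscr I$ and lift it to $r\in\mathscr R$. The endomorphism $\operatorname{ad}r$ of $V$ preserves the filtration and acts on $\operatorname{gr}_i$ by the scalar $if$. Over the fraction field it is therefore diagonalisable, with projectors
$$p_i=\prod_{j\ne i}\frac{\operatorname{ad}r-jf}{(i-j)f},$$
where $j$ runs over the degrees that occur. So $f^dp_i$ preserves $V$.

Let $V^{(i)}$ be the intersection of $V$ with the $i$-th eigenspace. It is reflexive, it embeds in $\operatorname{gr}_i$, and its image contains $f^d\operatorname{gr}_i$. Passing to double duals gives $f^dN_i\subset V^{(i)}\subset\operatorname{gr}_i$. Thus $N_i/\operatorname{gr}_i$ has at most $d$ generators and is killed by $f^d$ for every $f\in\mathscr I$.

If $\mathscr I=A$ this module vanishes. Otherwise choose a minimal reduction $(f_1,f_2)$ of $\mathscr I$. Lech's inequality [Lech] bounds the multiplicity of $\mathscr I$ by $2\operatorname{length}A/\mathscr I$, so
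$$\operatorname{length}(N_i/\operatorname{gr}_i)_x\le d\cdot\operatorname{length}A/(f_1^d,f_2^d)=d^3\operatorname{mult}(\mathscr I)\le2d^3\operatorname{length}A/\mathscr I .$$
Summing over $x$ and $i$ bounds the second sum. ∎

**Proposition 3.1.3.** *For each $b$ there is $\varepsilon>0$ such that the $b$-reducible locus in $\mathcal M_\Delta$ has dimension at most $(1-\varepsilon)\Delta+O(1)$.*

*Proof.* Take a family over $S$ carrying a reduction. After shrinking $S$, the reduction is defined outside a closed subset of $X\times S$ which is finite over $S$. Let $U\subset X$ be its domain at $s$.

The character $\chi=\bigotimes_{i\ge1}\det\mathfrak g_{\ge i}$ of $P_h$ has differential $\frac12\langle h,\cdot\rangle$, where $\langle\cdot,\cdot\rangle$ is the Killing form. So $d\chi$ identifies $V_0/\mathscr R^\perp$ with $\mathcal O_U$ over $U$. The line bundle associated with $\chi$ extends to the smooth variety $X\times S$.

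For $v\in T_s$, the restriction $v|_U$ lifts to $H^1(U,V_0)$. The image of this lift in $H^1(U,\mathcal O)$ is the deformation class of that line bundle, so it comes from $H^1(X,\mathcal O)$. The map $H^1(X,\mathscr R^\vee)\to H^1(U,\mathscr R^\vee)$ is injective, because $\mathscr R^\vee$ is locally free and $X\setminus U$ is finite. Consequently the image of $T_s$ under the map
$$H^1(X,V)\to H^1(X,\mathscr R^\vee)$$
induced by the Killing form has dimension at most $h^1(\mathcal O_X)$.

The map $V\to\mathscr R^\vee$ has kernel $\mathscr R^\perp$ and finite length cokernel. So the displayed map has cokernel of dimension at most $h^2(\mathscr R^\perp)=O(1)$, and
$$\dim T_s\le\Delta-h^1(\mathscr R^\vee)+O(1).$$
Finally $\Delta\lesssim\kappa(\mathscr R)=\kappa(\mathscr R^\vee)\lesssim h^1(\mathscr R^\vee)$ by 3.1.2 and 2.1.2. ∎

### 3.2. Restriction to curves

Let $D\subset X$ be an integral curve with normalisation $\nu:\widetilde D\to X$. Write $\delta_D(E)\ge0$ for the largest degree of a subsheaf of $\nu^*V$. For fixed $c\ge H^2$, let $\delta_c(E)$ be the maximum of $\delta_D(E)$ over all $D$ with $\deg D\le c$.

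**Proposition 3.2.1.** *The locus in $\mathcal M_\Delta$ where $\delta_c\ge t$ has dimension at most $\Delta-t+O(1)$, uniformly in $t$.*

*Proof.* The curves depend on $O(1)$ parameters. Restricting $S$ to a general fibre over the parameter space lowers $\dim T_s$ by at most $O(1)$. So we may assume that $D$ is fixed and $\delta_D\ge t$.

The part of non-negative slope in the Harder–Narasimhan filtration of $\nu^*V$ defines the canonical parabolic reduction of $\nu^*E$. Let $Q$ be the quotient of $\nu^*V$ by it, so that $\deg Q=-\delta_D$. After shrinking $S$ this reduction varies in a family, and hence $T_s$ maps to zero in $H^1(\widetilde D,Q)$.

The maps $H^1(D,V|_D)\to H^1(\widetilde D,\nu^*V)\to H^1(\widetilde D,Q)$ are surjective. The cokernel of $H^1(X,V)\to H^1(D,V|_D)$ has dimension at most $h^2(V(-D))=O(1)$. Since $h^1(Q)\ge t-d$ by Riemann–Roch, the claim follows. ∎

**Lemma 3.2.2.** *Let $F\subset V$ be saturated and controlled. Let $\psi:F\to W$ be an injection into a controlled locally free sheaf. Then there is $c=O(1)$ such that*
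$$\dim\ker\big(H^1(F)\to H^1(W)\big)\lesssim\delta_c(E).$$

*Proof.* Let $W'\subset W$ be the saturation of $\psi(F)$. The kernel of $H^1(W')\to H^1(W)$ has dimension at most $h^0(W/W')=O(1)$.

The determinant of $F\to W'$ vanishes on a divisor $D$ of degree $O(1)$. The adjugate gives a factorisation $F\to W'\to F(D)$ of the canonical map. So the kernel of $H^1(F)\to H^1(W')$ has dimension at most $h^0(F(D)|_D)$. This is at most $h^0(V(D)|_D)$, since $V/F$ is torsion-free.

Write $D=D_1+\dots+D_m$ with each $D_j$ integral. Then $V(D)|_D$ is filtered with quotients $V(D_1+\dots+D_j)|_{D_j}$. The number $m$ and the intersection numbers $D_i\cdot D_j$ are $O(1)$, because curves of bounded degree form a bounded family. Pulling back to the normalisations gives $h^0(V(D)|_D)\lesssim\delta_c(E)$ for $c\ge\deg D$. ∎

### 3.3. Twisted adjoint sections

**Definition 3.3.1.** Fix $b\ge0$ and a line bundle $L$. A bundle $E\in\mathcal M_\Delta$ is *$(b,L)$-special* if it is $b$-reducible or $H^0(V\otimes L)\ne0$.

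**Theorem 3.3.2.** *For each $(b,L)$ there is $\varepsilon>0$ such that, for all $\Delta$, the $(b,L)$-special locus in $\mathcal M_\Delta$ has dimension at most $(1-\varepsilon)\Delta+O(1)$.*

*Proof.* By 3.1.3 it suffices to consider an irreducible locus $\mathcal Z$ dominated by a family with a section $\theta$ of $V\otimes L$ that is nonzero for each $s$.

Suppose first that $\theta$ is nilpotent for general $s$. Its Jacobson–Morozov parabolic is canonical, so it is defined over $\mathbb C(X)$. It gives a rational reduction to some $P_h$, where $h$ is the weighted Dynkin diagram of $\theta$. For $i\ge1$ the map
$$(\operatorname{ad}\theta)^i:N_{-i}\to N_i\otimes L^i$$
is generically an isomorphism. As $N_{-i}\cong N_i^\vee$, we get $2\deg N_i\ge-i\operatorname{rk}(N_i)\deg L$. Hence $E$ is $b'$-reducible with $b'=O(1)$, and 3.1.3 applies.

Suppose now that $\theta$ is not nilpotent. Let $F\subset V$ be the saturation of the image of $(\operatorname{ad}\theta)^d:V\otimes L^{-d}\to V$. That image is a quotient of $V\otimes L^{-d}$, so it has degree $\ge-O(1)$ and $F$ is controlled.

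At the geometric generic point, $F$ is the sum $\mathfrak m\ne0$ of the generalised eigenspaces of $\operatorname{ad}\theta$ with nonzero eigenvalue. The generalised kernel normalises $\mathfrak m$. So $\mathfrak m+[\mathfrak m,\mathfrak m]$ is a nonzero ideal, and hence equals $\mathfrak g$. We therefore have two injections
$$\operatorname{ad}\theta:F\to V\otimes L,\qquad V\to F^\vee\oplus(F^\vee\otimes F^\vee).$$
The second is dual to the map given by inclusion and bracket.

Let $\rho$ be the rank of $\operatorname{ad}\theta:H^1(V)\to H^1(V\otimes L)$. Applying 3.2.2 to the two injections, and then 2.1.2, gives for some $c=O(1)$
$$h^1(F)\lesssim\rho+\delta_c(E),\qquad\Delta\lesssim h^1(F)+\delta_c(E).$$
Thus $\Delta\lesssim\rho+\delta_c(E)$.

Since $\theta$ extends over $S$, the space $T_s$ is killed by $\operatorname{ad}\theta$. So $\dim\mathcal Z\le\Delta-\rho+O(1)$. By 3.2.1 we also have $\dim\mathcal Z\le\Delta-\delta_c(E)+O(1)$ for general $E\in\mathcal Z$. Averaging the two bounds finishes the proof. ∎

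## 4. Degenerations

### 4.1. Punctured families

Call a bundle on $X$ *good* if it is semistable and $H^2(V)=0$. Good bundles form a smooth open substack of $\mathcal M_\Delta$. Let $\Pi_\Delta$ be its finite set of connected components. A good bundle $E$ defined over an extension of $\mathbb C$ has a *class* $[E]\in\Pi_\Delta$. We extend ground fields freely, as this does not change classes.

Let $Y$ be $X$ or $\mathbb P^2$, and let $R$ be a regular noetherian domain containing $\mathbb C$. A *punctured family* over $R$ is a $G$-bundle $\mathcal E$ on $Y_R\setminus\Sigma$, where $\Sigma$ is a finite union of disjoint sections. Write $j$ for the inclusion into $Y_R$. Each fibre of $\mathcal E$ extends to a bundle on the whole surface, which we again call the fibre.

The family itself extends across $\Sigma$ exactly where $j_*$ of a faithful associated vector bundle is locally free. This follows from Hartogs' theorem, since $\mathrm{GL}_n/G$ is affine. It can be tested on the completion along $\Sigma$. Let $R^\circ\subset\operatorname{Spec}R$ be the open set over which $\mathcal E$ extends.

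A *degeneration* is a punctured family over $k[[t]]$, with $k$ a field. Its special fibre $E_0$ is the *limit*. The sheaf $\mathcal V=j_*\operatorname{ad}\mathcal E$ is reflexive and flat over $k[[t]]$, and $\mathcal V/t\mathcal V$ is a subsheaf of $\operatorname{ad}E_0$ of finite colength. The colength at $x\in\Sigma$ is the *length at $x$*, and the total colength $\ell$ is the *length* of the degeneration. The generic fibre has $\Delta=\Delta(E_0)+\ell$.

If the length at $x$ is zero, then $\mathcal E$ extends over $x$. Indeed the bundle for the adjoint group extends, and the punctured spectrum of $\bar k[[t,x,y]]$ is simply connected. By purity, the limit and the generic fibre have the same $\xi$.

If $Y=X$ and $E_0$ is good, then the generic fibre is good, by semicontinuity applied to $\mathcal V$. We call its class the *class of the degeneration*. Since goodness is open and $R$ is a domain, we have the following.

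**Lemma 4.1.1.** *Fix a punctured family on $X$ over $R$. Consider its pullbacks along homomorphisms $R\to k[[t]]$ that send the generic point into $R^\circ$. All of these which have a good limit have the same class, namely that of the generic fibre over $R$.* ∎

### 4.2. Grafting

Suppose that $R$ is complete with respect to an ideal $\mathfrak a$, and put $R_n=R/\mathfrak a^{n+1}$. Write $\mathbb D_R=\operatorname{Spec}R[[x,y]]$ and $\mathbb D_R^\times=\mathbb D_R\setminus\{x=y=0\}$. A *germ* over $R$ is a $G$-bundle on $\mathbb D^\times_R$ with a trivialisation over $\mathbb D_{R_0}^\times$.

Fix the following data:

- disjoint sections $x_1,\dots,x_m$ of $Y_R$, with formal coordinates;
- a bundle $E_0$ on $Y_{R_0}$, trivialised on each of the resulting copies of $\mathbb D_{R_0}$;
- germs $\gamma_1,\dots,\gamma_m$ over $R$.

A *graft* is a punctured family identified with $E_0$ modulo $\mathfrak a$ and with $\gamma_i$ on the $i$-th copy of $\mathbb D_R^\times$, compatibly with the trivialisations. After extending $k$, every degeneration is a graft of germs onto its limit. Its length at $x_i$ depends only on $\gamma_i$.

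**Lemma 4.2.1.** *If $H^2(Y_{R_0},\operatorname{ad}E_0)=0$, then a graft exists.*

*Proof.* We first construct compatible bundles $\mathcal E_n$ on $Y_{R_n}\setminus\Sigma$, identified with the germs modulo $\mathfrak a^{n+1}$. Put $\mathcal A=\operatorname{ad}E_0\otimes\mathfrak a^{n+1}/\mathfrak a^{n+2}$, and let $\mathcal K$ be the homotopy fibre of
$$R\Gamma(Y_{R_0}\setminus\Sigma,\mathcal A)\to\bigoplus_iR\Gamma(\mathbb D^\times_{R_0},\mathcal A).$$
The obstruction to passing from $n$ to $n+1$ lies in $H^2(\mathcal K)$, and the solutions form a torsor under $H^1(\mathcal K)$. By excision for local cohomology, $\mathcal K$ is also the fibre of $R\Gamma(Y_{R_0},\mathcal A)\to\bigoplus_i\Gamma(\mathbb D_{R_0},\mathcal A)$. So $H^2(\mathcal K)=H^2(Y_{R_0},\mathcal A)$, which vanishes because $H^2$ is right exact. Hence the $\mathcal E_n$ exist.

Let $W$ be a representation of $G$. The sheaves $\mathcal W_i=j_*\gamma_i(W)$ on $\mathbb D_R$ are coherent, since $R$ is regular. By formal glueing [St, Tag 05ES], $\mathcal E_n(W)$ and the $\mathcal W_i/\mathfrak a^{n+1}\mathcal W_i$ define a compatible system of coherent sheaves on the $Y_{R_n}$. Grothendieck's existence theorem gives a coherent sheaf $\mathcal W$ on $Y_R$ whose completion along $x_i$ is $\mathcal W_i$.

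Every closed point of $Y_R$ lies over $R_0$. At those outside $\Sigma$, the sheaf $\mathcal W$ is locally free by the local flatness criterion. Near those on $\Sigma$, it is locally free away from $\Sigma$ because $\mathcal W_i$ is. The construction is functorial in $W$ and compatible with tensor products away from $\Sigma$. It therefore defines the required $G$-bundle. ∎

**Lemma 4.2.2.** *If $Y=X$, $R=k[[t]]$, $\mathfrak a=(t)$ and $E_0$ is good, then any two grafts of the same data have the same class.*

*Proof.* Pull the data back to $R'=k[s][[t]]$ and repeat the construction. Inductively we can arrange that $\mathcal E_n$ restricts to the two given grafts at $s=0$ and $s=1$. Indeed, if a chosen lift differs from them by $c_0,c_1\in H^1(\mathcal K)$, we correct it by $(1-s)c_0+sc_1$.

The sheaves $\mathcal W_i$ commute with the flat base change $R\to R'$. So the resulting graft restricts to the two given ones. It extends across $\Sigma$ where $t\ne0$, because the germs do. Apply 4.1.1. ∎

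### 4.3. The class of a degeneration

Let $o=[0:0:1]\in\mathbb P^2$, and let $L_\infty$ be the line $w=0$. Let $\mathcal N_\ell$ be the fine moduli space of $G$-bundles on $\mathbb P^2$ with $\Delta=\ell$, trivialised along $L_\infty$. Such framed bundles lift uniquely to $\widetilde G$. We use the following published result.

*The space $\mathcal N_\ell$ is non-empty exactly when $\ell\in e\mathbb Z_{\ge0}$, and it is then a smooth irreducible variety* ([BFG, Prop. 2.25]; see [BFN, §2.2]).

The adjoint bundle of a framed bundle is trivial on a line, hence semistable, so its $H^2$ vanishes. Thus we can graft any germ $\gamma$ over $k[[t]]$ onto any $F_0\in\mathcal N_{\ell'}(k)$ at $o$. Call the result $\mathcal F$. The framing of $F_0$ extends to $\mathcal F$, since $H^1(L_\infty,\mathcal O)=0$. If $\gamma$ has length $\ell$, the generic fibre $F$ is a point of $\mathcal N_{\ell+\ell'}$. Taking $F_0$ trivial gives:

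**Lemma 4.3.1.** *The length of a degeneration at any point is a multiple of $e$.* ∎

Consider the scaling map
$$\sigma:(\mathbb P^2\setminus o)\times\mathbb A^1\to\mathbb P^2\setminus o,\qquad([x:y:w],u)\mapsto[x:y:uw].$$
At $u=0$ it is the projection to $L_\infty$. So for $F\in\mathcal N_\ell(R_0)$ the framing trivialises $\sigma^*F$ modulo $u$, and we obtain a *standard germ* $\operatorname{st}(F)$ over $R_0[[u]]$. It extends over $u\ne0$. When $R_0$ is a field its length is $\ell$.

**Proposition 4.3.2.** *There are maps $\tau:\Pi_\Delta\to\Pi_{\Delta+e}$, preserving $\xi$, such that every degeneration on $X$ with good limit $E_0$ and length $me$ has class $\tau^m[E_0]$.*

*Proof.* By 4.2.2 we may compute the class from any graft of the same data. In each step we graft over a larger base and apply 4.1.1.

*Step 1. For a single point $x$, the class depends only on $E_0$, $x$ and the length $\ell$.*

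Let $\gamma$ be the germ, and form $\mathcal F$ and $F$ with $F_0$ trivial. The bundle $\sigma^*\mathcal F$ over $k[[t]][u]$ is trivialised modulo $t$ and modulo $u$, compatibly. Hence it is trivialised modulo $ut$. It therefore gives a germ over the $(ut)$-adic completion $R$ of $k[[t]][u]$, and this germ extends over $ut\ne0$. The ring $R$ is regular with connected spectrum, so it is a domain.

Graft this germ onto $E_0$. Setting $u=1$ gives a graft of $\gamma$. The map $R\to k((t))[[u]]$ gives a graft of $\operatorname{st}(F)$. So these two have the same class.

Next let $\operatorname{Spec}R_0$ be an affine open subset of $(\mathcal N_\ell)_k$ containing $F$, and graft the universal standard germ over $R_0[[u]]$. This shows that we may replace $F$ by the generic point of $(\mathcal N_\ell)_k$. So the class is independent of $\gamma$. A change of coordinates or of trivialisation merely replaces $\gamma$ by another germ of the same length.

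*Step 2. It depends only on $[E_0]$ and $\ell$.*

Let $\mathcal U$ be the component of the good locus containing $E_0$. After a field extension, $(E_0,x)$ lifts to an irreducible affine variety $\operatorname{Spec}R_0$, smooth over $\mathcal U\times X$, on which coordinates and a trivialisation exist. Graft a fixed germ of length $\ell$ over $R_0[[t]]$. This shows that we may replace $(E_0,x)$ by the generic point of $\mathcal U\times X$. Denote the resulting class by $\tau_\ell[E_0]$.

*Step 3. Germs of lengths $\ell_1,\dots,\ell_m$ give the class $\tau_{\ell_1}\cdots\tau_{\ell_m}[E_0]$.*

Graft over $k[[t_1,t_2]]$, with $\mathfrak a$ the maximal ideal, using the parameter $t_1$ in $\gamma_1$ and $t_2$ in the other germs. The family extends over $t_1t_2\ne0$. Setting $t_1=t_2=t$ gives the original data.

The pullback to $k((t_2))[[t_1]]$ has length $\ell_1$, concentrated at $x_1$. Its limit is the generic fibre of a graft of $\gamma_2,\dots,\gamma_m$ onto $E_0$. The claim follows by induction.

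*Step 4. We have $\tau_\ell\tau_{\ell'}=\tau_{\ell+\ell'}$.*

Form $\mathcal F$ and $F$ from some $F_0\in\mathcal N_{\ell'}(\mathbb C)$ and a germ of length $\ell$. Then $\sigma^*\mathcal F$ gives a germ over $\mathbb C[[t,u]]$, with $\mathfrak a=(u)$, which extends over $ut\ne0$. Graft it onto a good bundle $E_0$.

Over $\mathbb C((t))[[u]]$ we get a graft of $\operatorname{st}(F)$, of class $\tau_{\ell+\ell'}[E_0]$. Over $\mathbb C((u))[[t]]$ we get a degeneration of length $\ell$, whose limit is the generic fibre of a graft of $\operatorname{st}(F_0)$. Its class is $\tau_\ell\tau_{\ell'}[E_0]$.

Now put $\tau=\tau_e$ and use 4.3.1. ∎

### 4.4. Merging components

We need Serre's Conjecture II for $\mathbb C(X)$: *every torsor under a simply connected semisimple group over $\mathbb C(X)$ is trivial* [JHS, §1].

**Proposition 4.4.1.** *If $E_1$ and $E_2$ are good and have the same $\xi$, then $\tau^{m_1}[E_1]=\tau^{m_2}[E_2]$ for some $m_1,m_2\ge0$.*

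*Proof.* Let $\mathcal G$ be the inner twist of $\widetilde G$ by $E_1$. Since the classes $\xi$ agree, $E_2$ is the twist of $E_1$ by a $\mathcal G$-torsor $\mathcal P$. This torsor is trivial on a dense open set $U$.

Let $A_1,\dots,A_r$ be the completed local rings of $X$ at the generic points of the curves in $X\setminus U$, with fraction fields $K_i$. Their residue fields are $C_1$ fields. By Steinberg's theorem and Hensel's lemma, $E_1$ and $\mathcal P$ are trivial over $A_i$. So, away from a finite set, $\mathcal P$ is obtained by glueing trivial torsors along elements $g_i\in\widetilde G(K_i)$.

As $\widetilde G$ is split and simply connected, each $g_i$ is a product of root elements $u_\alpha(f)$. Replacing each factor by $u_\alpha(sf)$ gives $g_i(s)\in\widetilde G(K_i[s])$, with $g_i(0)=1$ and $g_i(1)=g_i$. Glue along the $g_i(s)$ by the Beauville–Laszlo theorem, spread out, and twist $E_1$ by the result.

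We obtain a punctured family over $\mathbb C[s]$ whose fibres at $0$ and $1$ are $E_1$ and $E_2$. Its completions at these two points have the same class by 4.1.1. Now apply 4.3.2. ∎

## 5. Existence of degenerations

Fix a smooth curve $C\in|nH|$, of genus $g$, with $n$ so large that $C^2+1-g\ge2$ and $K_X(2C)$ has a nonzero section. In this section *special* means $(b,L)$-special for
$$b=2d\,C\cdot H,\qquad L=K_X(2C).$$
A semistable bundle that is not special is stable and good, and has $H^0(V)=0$.

### 5.1. Hecke modifications

**Lemma 5.1.1.** *Let $E$ be semistable and not special. Let $E'$ agree with $E$ outside $C$, and suppose that $V(-2C)\subset V'\subset V(2C)$, where $V'=\operatorname{ad}E'$. Then $E'$ is good.*

*Proof.* We have $H^0(V'\otimes K_X)\subset H^0(V\otimes L)=0$. A destabilising reduction of $E'$ to a maximal parabolic has $\deg V_i'\ge0$ for all $i\ge1$. It induces a reduction of $E$ with $V_i\supset V_i'(-2C)$. So $E$ would be $b$-reducible. ∎

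**Proposition 5.1.2.** *Let $E$ be semistable and not special, and suppose that $E|_C$ is not semistable. Then $[E]$ is the class of a degeneration with good limit and positive length.*

*Proof.* Choose a destabilising reduction of $E|_C$ to a maximal parabolic $P=P_h$, where $h$ is a fundamental coweight. Let $a$ be the top degree of the grading. The subbundle $V_a\subset V|_C$ corresponding to $\mathfrak g_a$ has positive degree. Let $r$ be its rank.

In the loop group $G((z))$, let $J$ be the identity component of
$$\{\gamma: z^{h/a}\gamma z^{-h/a}\in G[[z^{1/a}]]\}.$$
This is a parahoric subgroup. Its intersection $J_0$ with $G[[z]]$ is the preimage of $P$, and
$$\operatorname{Lie}J=\operatorname{Lie}J_0\oplus z^{-1}\mathfrak g_a .$$
The quotient $\Omega=J/J_0$ is a flag variety of the reductive quotient $\bar J$ of $J$. It is a closed subvariety of the affine Grassmannian, with tangent space $z^{-1}\mathfrak g_a$ at the base point. Elements of $J$ act on $\mathfrak g((z))$ with poles of order at most $2$.

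Cover $C$ by affine open sets $C_\alpha=\operatorname{Spec}\Lambda_\alpha$. Identify the formal neighbourhood of $C_\alpha$ in $X$ with $\operatorname{Spf}\Lambda_\alpha[[z]]$, and trivialise $E$ on it compatibly with the reduction. On an overlap $\operatorname{Spec}\Lambda$, these choices differ by an element of $J_0(\Lambda)$ and an automorphism of $\Lambda[[z]]$ that is the identity modulo $z$.

Such an automorphism preserves $J$ and $J_0$. The map $J\to\bar J$ is given by conjugating by $z^{h/a}$ and setting $z=0$. So the automorphism acts on $\bar J$ algebraically over $\Lambda$, through the unit by which it rescales $z$. The products $C_\alpha\times\Omega$ therefore glue to a smooth projective fibration $\mathcal Y\to C$. The base points form a section $y_0$ with normal bundle $V_a\otimes\mathcal O(C)|_C$.

By Beauville–Laszlo glueing, a family of sections of $\mathcal Y$ defines a family of modifications of $E$ along $C$, and $y_0$ gives $E$ itself. All these modifications are good by 5.1.1.

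The scheme of sections has dimension at $y_0$ at least
$$\chi\big(V_a\otimes\mathcal O(C)|_C\big)\ge r(C^2+1-g)\ge2r .$$
Fixing the value at a point $p\in C$ imposes at most $r$ conditions. So there is a non-constant family of sections, over a smooth connected curve, that contains $y_0$ and is constant at $p$. Let $S$ be the smooth completion of this curve.

The rational map $C\times S\dashrightarrow\mathcal Y$ is not a morphism. If it were, it would contract $\{p\}\times S$, and so be independent of $S$ by the rigidity lemma. Let $(q,s)$ be a point of indeterminacy.

The rational map defines a bundle on $X\times S$ minus a finite set. This bundle does not extend over $(q,s)$. Otherwise it would define, near $(q,s)$, a morphism from $C\times S$ to the affine Grassmannian extending the rational map, and this morphism would land in the closed subvariety $\Omega$.

Completing at $s$ thus gives a degeneration of positive length. Its limit is the modification defined by a section of $\mathcal Y$, so it is good. Its class is $[E]$, because the family contains $y_0$. ∎

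### 5.2. The Donaldson–Uhlenbeck space

We use two published results.

**(A) Semistable reduction** [Bal, Theorem 1.1]. *After a finite base change, a semistable $G$-bundle on $X_{\mathbb C((t))}$ is the generic fibre of a degeneration with semistable limit.*

**(B)** [HL, §8.2, Theorems 8.2.8 and 8.2.11]. *There is a projective scheme $\mathsf M$ such that every flat family of slope semistable sheaves of rank $d$, with trivial determinant and $c_2=\Delta$, defines a morphism from its base to $\mathsf M$. Two sheaves $F$ give the same point if and only if they have the same $\operatorname{gr}(F)^{\vee\vee}$ and the same cycle of $\operatorname{gr}(F)^{\vee\vee}/\operatorname{gr}(F)$. Here $\operatorname{gr}(F)$ is a torsion-free Jordan–Hölder graded sheaf. An ample line bundle on $\mathsf M$ pulls back to a power of Donaldson's determinant line bundle.*

For a locally free family $\mathcal V$ with trivial determinant over a complete curve $S$, the degree of this determinant line bundle is a positive multiple of $c_2(\mathcal V)\cdot[H\times S]$.

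**Proposition 5.2.1.** *For large $\Delta$, the map $\tau:\Pi_{\Delta-e}\to\Pi_\Delta$ is surjective.*

*Proof.* Let $\mathfrak c\in\Pi_\Delta$. By 4.3.2 it is enough to find a degeneration of class $\mathfrak c$ with good limit and positive length. By 5.1.2 we may assume that every non-special bundle in $\mathfrak c$ is semistable on $C$.

Let $\mathsf B\subset\mathsf M$ be the set of points represented by subsheaves $F\subset\operatorname{ad}E_0$ of the following kind:

- $E_0\in\mathcal M_{\Delta'}$ is special, with $0\le\Delta'\le\Delta$;
- $F$ has colength $\Delta-\Delta'$, and the quotient is supported at no more than $(\Delta-\Delta')/4$ points.

These sheaves are parametrised by constructible subsets of relative Quot schemes. By (B), the point of $\mathsf M$ depends only on $E_0$ and the cycle of the quotient. As $\dim\operatorname{Aut}E_0\le d$, Theorem 3.3.2 gives
$$\dim\overline{\mathsf B}\le\max_{\Delta'}\Big((1-\varepsilon)\Delta'+\tfrac12(\Delta-\Delta')\Big)+O(1)\le(1-\varepsilon)\Delta+O(1),$$
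where we have taken $\varepsilon\le\frac12$.

The component $\mathfrak c$ has dimension $\Delta-d\chi(\mathcal O_X)$. So for large $\Delta$ its general member is not special. Choose a smooth variety $Z$, étale over $\mathfrak c$, all of whose members are non-special.

The map $Z\to\mathsf M$ has finite fibres. Indeed, the adjoint bundles are polystable, so along a curve in a fibre they would all be isomorphic as vector bundles. This is impossible, because $V$ is a direct summand of $\mathcal End(V)$ and so $H^1(V)\to H^1(\mathcal End\,V)$ is injective.

Restriction gives a morphism from $Z$ to the moduli space $\mathsf M_C$ of semistable bundles on $C$ of rank $d$ and trivial determinant. Since $\dim\mathsf M_C=O(1)$, some fibre has a component $Z'$ of dimension at least $\Delta-O(1)$. For large $\Delta$ this is at least $\dim\overline{\mathsf B}+2$. So a general complete intersection curve in the closure of the image of $Z'$ in $\mathsf M$ avoids $\overline{\mathsf B}$.

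Lift a component of this curve to a curve in $Z'$, pass to a finite cover, and complete it to a smooth projective curve $S$. By (A), we may assume that the family extends to a bundle $\mathcal E$ on $X\times S$ minus a finite set, with all fibres $E_s$ semistable. The sheaf $\mathcal V=j_*\operatorname{ad}\mathcal E$ defines a non-constant morphism $S\to\mathsf M\setminus\mathsf B$.

By 4.3.1, each nonzero local colength of $\mathcal V_s\subset\operatorname{ad}E_s$ is at least $4$. So if some $E_s$ were special, $\mathcal V_s$ would give a point of $\mathsf B$. Hence all the $E_s$ are non-special, and therefore good. If the length at some $s$ is positive, we are done.

Otherwise $\mathcal E$ is a complete family of non-special bundles in $\mathfrak c$. They are all semistable on $C$, and the induced map $S\to\mathsf M_C$ is constant. So the determinant of cohomology of $\mathcal V|_{C\times S}$ has degree zero. By Grothendieck–Riemann–Roch, $c_2(\mathcal V)\cdot[C\times S]=0$. As $C\in|nH|$, statement (B) shows that $S\to\mathsf M$ is constant, a contradiction. ∎

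## 6. The Main Results

### 6.1. Local structure

**Theorem 6.1.1.** *There is $\varepsilon>0$ such that the following holds for large $\Delta$. The stack $\mathcal M_\Delta$ is normal and a local complete intersection, of pure dimension $\Delta-d\chi(\mathcal O_X)$. The locus where $H^2(V)\ne0$ has codimension at least $\varepsilon\Delta$, and stable bundles are dense.*

*Proof.* The miniversal deformation space of $E$ is cut out by at most $h^2(V)$ equations in a smooth space of dimension $h^1(V)$. Also $\dim\operatorname{Aut}E=h^0(V)$. So every component of $\mathcal M_\Delta$ has dimension at least
$$-\chi(V)=\Delta-d\chi(\mathcal O_X).$$

By Serre duality, a bundle that is obstructed or not stable is $(0,K_X)$-special. By 3.3.2, for large $\Delta$ the special locus has codimension at least $\varepsilon\Delta\ge2$ in every component, after decreasing $\varepsilon$. Outside it the stack is smooth of dimension $-\chi(V)$.

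Thus every component has exactly this dimension, and the $h^2(V)$ equations form a regular sequence. A local complete intersection that is regular in codimension one is normal. ∎

### 6.2. Irreducibility

**Theorem 6.2.1.** *For large $\Delta$, each non-empty stack $\mathcal M_\Delta^\xi$ is irreducible.*

*Proof.* There are finitely many $\xi$, so fix one. Let $\Pi^\xi_\Delta\subset\Pi_\Delta$ be the corresponding subset. By 6.1.1 the good locus is dense, and it is smooth. So it suffices to show that $\Pi_\Delta^\xi$ has at most one element.

Choose $\Delta_1$ such that 5.2.1 holds for all $\Delta\ge\Delta_1$. Then each $\Pi^\xi_\Delta$ with $\Delta\ge\Delta_1$ is the image, under a power of $\tau$, of one of the finite sets $\Pi^\xi_{\Delta'}$ with $\Delta_1-e\le\Delta'<\Delta_1$.

By 4.4.1, any two elements of $\Pi^\xi_{\Delta'}$ have the same image under suitable powers of $\tau$. The two exponents are equal, since the two elements have the same $\Delta'$. So a single power $\tau^m$ is constant on each of these finitely many finite sets. The claim follows for $\Delta\ge\Delta_1+me$. ∎

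Theorems 6.1.1 and 6.2.1 together give the theorem of the introduction.

**Corollary 6.2.2.** *For large $\Delta$, the coarse moduli space of slope stable $G$-bundles of type $(\xi,\Delta)$, when non-empty, is an irreducible normal variety. If $H'$ is a second polarisation, then for large $\Delta$ the stacks $\mathcal M_\Delta^\xi$ for $H$ and for $H'$ have a common dense open substack.*

*Proof.* Stable bundles have finite automorphism groups. So the coarse space is étale locally the quotient of a normal scheme by a finite group, and the first claim follows.

Fix a smooth curve $C'\in|nH'|$ of genus at least $2$. By 3.3.2, a general $H$-semistable bundle has $H^2(V)=H^2(V(-C'))=0$. So the restriction map to the stack of $G$-bundles on $C'$ is smooth at that point. Semistable bundles are dense in the latter stack. Hence a general $H$-semistable bundle is semistable on $C'$, and therefore $H'$-semistable. The same holds with $H$ and $H'$ interchanged. ∎
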